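\documentclass[12pt]{article}
\usepackage[leqno]{mathtools}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\bT{{\mathbb T}}
\newcommand\E{{\mathbb E}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cH{{\mathcal H}}
\newcommand\cJ{{\mathcal J}}
\newcommand\cK{{\mathcal K}}
\newcommand\cM{{\mathcal M}}
\newcommand\cU{{\mathcal U}}
\newcommand\cW{{\mathcal W}}
\newcommand\tR{\widetilde R}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Var{\operatorname{Var}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newenvironment{claim}{\refstepcounter{equation}%
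\begin{trivlist}\item[\hskip\labelsep(\theequation)]}{\end{trivlist}}

\begin{document}

\title{Adiabatic Asymptotics for Electron--Phonon Systems\\
and the Eliashberg Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the Migdal--Eliashberg equations of superconductivity from a class
of finite-range electron--phonon Hamiltonians, in the limit of heavy ions at
fixed coupling and on both sides of the critical temperature. We also
calculate, in the thermodynamic limit, the pair amplitude produced by a
pairing field which is negligible compared with the temperature.
\end{abstract}

\section{Introduction}

The theory of Migdal \cite{Mi} and Eliashberg \cite{El}, which is the
quantitative form of the BCS theory of superconductivity \cite{BCS}, is a
recipe for the \emph{electron Green function}
\begin{equation}
G_n(p)=\int_0^\beta e^{ih\omega_n\tau}
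\bigl\langle e^{\tau H}\Psi_pe^{-\tau H}\Psi_p^*\bigr\rangle\,d\tau,
\qquad
\Psi_p=\begin{pmatrix}c_{p\uparrow}\\ c^*_{-p\downarrow}\end{pmatrix},
\label{green}
\end{equation}
in the Gibbs state of the electron--phonon Hamiltonian
\begin{equation}
H=\sum_{x,x',\sigma}\bigl(A+\phi(X)\bigr)_{xx'}c^*_{x\sigma}c_{x'\sigma}
+\frac12\sum_y\bigl(-h^2\Delta_{X_y}+|X_y|^2\bigr)
-\eta\sum_x(P_x+P_x^*).
\label{ham}
\end{equation}
Here $x,x',y\in\Lambda=(\bZ/L\bZ)^d$ with $d\ge2$, the $c_{x\sigma}$ are
fermion annihilation operators with unitary Fourier transforms $c_{p\sigma}$,
$X_y\in\bR^N$ are the displacements of the ions, and
$P_x=c_{x\downarrow}c_{x\uparrow}$. The small parameter $h$ is the phonon
frequency\footnote{That is, the inverse square root of the mass of an ion.}.
The temperature, the pairing field and the frequencies are measured in this
unit:
\begin{equation}
T=\beta^{-1}=th,\qquad \eta=bh,\qquad \omega_n=(2n+1)\pi t,\qquad
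\nu_m=2\pi mt .
\label{units}
\end{equation}
We let $h\to+0$ while $A$, $\phi$ and $t>0$ stay fixed. In particular the
coupling does not tend to zero.

Let $dp$ be the normalized measure on $\bT^d=(\bR/2\pi\bZ)^d$, and $|k|$ the
distance from $k\in\bT^d$ to $0$. We assume that
\begin{claim}\label{cond-a}
$A$ is the Fourier multiplier by a real even trigonometric polynomial $a(p)$,
which includes the chemical potential. The Fermi surface $\Sigma=\{a=0\}$ is
not empty and $\nabla a\ne0$ on it. For some $r\in(0,1)$ the measure
$d\wp=\delta(a(p))\,dp$ satisfies the \emph{non-nesting condition}
\[
\wp\{p\in\Sigma:\ |a(p+k)|\le s\}\le C(s/|k|)^r
\qquad\text{for all } k\ne0,\ s>0;
\]
\end{claim}
\begin{claim}\label{cond-phi}
$\phi(X)=\sum_{y,j}X_{y,j}Q_{y,j}$, where $Q_{y,j}$ is the translate by $y$
of a real symmetric finitely supported matrix $Q_j$. A uniform displacement
does not act on the electrons: $\sum_yQ_{y,j}=0$. The reflection
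$x\mapsto-x$ takes $Q_j$ to a translate of $\pm Q_j$.
\end{claim}
The \emph{vertex} $g(p,q)$ is the row with entries
$g_j(p,q)=\sum_{x,x'} e^{-ip\cdot x}(Q_j)_{xx'}e^{iq\cdot x'}$. By
(\ref{cond-phi}), $g(p,p)=0$ and $g(q,p)=\overline{g(p,q)}$. Writing
$a=a(p)$, $a'=a(p+k)$, $g=g(p+k,p)$, we assume finally that
\begin{equation}
\kappa:=\sup_k\Bigl\|\frac1\pi\int_{\bR}\int
\frac{g^*g\,dp\,ds}{\sqrt{(s^2+a^2)(s^2+a'^2)}}\Bigr\|<1 .
\label{cond-kappa}
\end{equation}
This condition keeps the lattice from distorting. The static polarization and
the effective interaction are
\begin{gather}
\chi(k)=\frac1\pi\int_{\bR}\int
\frac{(s^2-aa')\,g^*g\,dp\,ds}{(s^2+a^2)(s^2+a'^2)}
=2\int_{\{aa'<0\}}\frac{g^*g\,dp}{|a-a'|},\label{chi}\\
\lambda_m(p,q)=g(p,q)\bigl(1+\nu_m^2-\chi(p-q)\bigr)^{-1}g(p,q)^* .
\label{lambda}
\end{gather}
We have $0\le\chi\le\kappa$ and $\chi(-k)=\overline{\chi(k)}$. So $\lambda_m$
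is non-negative, symmetric in $p,q$, decreasing in $|m|$, and
$O((1+m^2)^{-1})$. The two \emph{Eliashberg equations} are the real and
imaginary parts of\,\footnote{In the customary notation
$z_n=Z_n(\Delta_n+i\omega_n)$, where $\Delta_n$ is the gap function and $Z_n$
the mass renormalization.}
\begin{equation}
z_n(p)=b+i\omega_n+\pi t\sum_{m\in\bZ}\int_\Sigma
\lambda_{n-m}(p,q)\frac{z_m(q)}{|z_m(q)|}\,d\wp(q).
\label{eli}
\end{equation}
The recipe says that, with the Pauli matrices $\sigma_j$,
\begin{gather}
G_n(p)^{-1}\approx\bigl(a(p)+h\varsigma(p)\bigr)\sigma_3
-ih\Im z_n(p)-h\Re z_n(p)\,\sigma_1,\label{recipe}\\
\varsigma(p)=-t\sum_m\operatorname{p.v.}\!\int\lambda_m(p,q)\frac{dq}{a(q)} .
\label{shift}
\end{gather}
The interaction terms in (\ref{recipe}) have size $h$. We prove
(\ref{recipe}) with an error $O(h^{1+\delta})$ for every $t>0$, including
those for which (\ref{eli}) with $b=0$ has a superconducting solution.

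The usual argument for (\ref{recipe}) discards Feynman diagrams. It has been
tested numerically \cite{E+}, but we know of no proof for a Hamiltonian of
finite range. Mean-field theory is known to be exact for the reduced BCS
interaction, which has infinite range \cite{Ha,BP}. The mathematical theories
of the BCS functional \cite{HS} and of the Eliashberg equations \cite{KAY}
take these objects as given. The electron--phonon system was analysed in
perturbation theory in \cite{FT}, while convergent expansions such as
\cite{BGM} stay above the pairing temperature. Reflection positivity gives
long-range order in special models in which a strong pair interaction is
present from the start \cite{Ko}. The recent results on the random phase
approximation \cite{CHN,BLPS} concern orders of the energy at which pairing is
not visible.

Our first estimates resemble Ivrii's treatment of the Dirac energy \cite{Iv}. He
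estimates a weighted Hilbert--Schmidt norm of the Fermi projector zone by
zone. Near the Fermi level he only counts states, and he keeps successive
approximations for the rest. For systems, the outcome is governed by the
measure of the set on which \emph{two} eigenvalues of the symbol are small at
once. Condition (\ref{cond-a}) is the counterpart, for the pair $a(p)$,
$a(p+k)$, of the condition in the last subsection of \cite{Iv}. Here the
weighted Hilbert--Schmidt norm is the Hessian of the effective action of the
ions. A similar splitting shows that the zone in which pairing takes place, and in
which successive approximations fail, hardly contributes to this Hessian.
Consequently the law of the ions is dominated by a log-concave measure, even
below the critical temperature.

Several other ideas are borrowed. The determinant representation is that of
\cite{BSS}. The pairing field plays the part of Girko's Hermitization
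\cite{Gi}; its connection with condensation was observed for QCD in
\cite{St}. The derivation of a Dyson equation from integration by parts and
concentration is standard for random matrices, and the closest versions known
to us are \cite{BBH,BDH}. Stability of such equations through a hyperbolic
metric goes back to \cite{HRS}. The reading of (\ref{eli}) as a chain of unit
vectors is that of \cite{YA}.

\begin{remark}\label{rem-intro}
(i) The non-nesting condition holds if $\Sigma$ is connected and lies in the
open cube $(-\pi,\pi)^d$, for instance if $a=\sum_i(1-\cos p_i)-E$ with
$0<E<2$. Indeed, the functions $|k|^{-1}a(\cdot+k)$ and their limits
$e\cdot\nabla a$, $|e|=1$, form a compact family in $C^\infty(\Sigma)$. They
are real-analytic. None vanishes identically, since a compact hypersurface in
$\bR^d$ is invariant under no translation and has normals in all directions.
So they vanish to a bounded order, and the one-dimensional sublevel set
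estimate applies in local charts.

\smallskip\noindent
(ii) Condition (\ref{cond-phi}) covers the breathing-mode coupling
$Q_j=\theta(|0\rangle\langle0|-|e_j\rangle\langle e_j|)$ and the optical
Su--Schrieffer--Heeger coupling
$Q_j=\theta(|0\rangle\langle e_j|-|0\rangle\langle-e_j|+\text{h.c.})$.
By Corollary~\ref{cor-chi}, $\kappa$ is always finite, so (\ref{cond-kappa})
holds for $|\theta|<\theta_0$, with $\theta_0$ independent of $h$ and $t$.

\smallskip\noindent
(iii) We do not cover the Holstein coupling, for which $g(p,p)\ne0$, acoustic
phonons, or Coulomb repulsion. Condition (\ref{cond-kappa}) is sufficient for
the stability of the lattice, and we do not claim that it is sharp.
\end{remark}

In Section~\ref{sect-1} we estimate the resolvent along a trajectory of the
ions, and then the law of these trajectories. In Section~\ref{sect-2} we
derive a closed equation for the Green function and solve it
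(Theorem~\ref{thm-green}). We then let $b\to0$ and pass to the thermodynamic
limit (Theorem~\ref{thm-pair}).

\section{Estimates}\label{sect-1}

Put $V=L^d$ and $\ell=h^{-\delta}$, and suppose that $h$ is small and
\begin{equation}
\ell^{-1}\le b\le1,\qquad h^{-3}\le L\le e^{\ell}.
\label{range}
\end{equation}
We write $f\lessapprox f'$ for $|f|\le C\ell^Cf'$. The letter $\epsilon$
denotes a positive exponent which may decrease from line to line. Neither $C$
nor $\epsilon$ depends on $\delta,h,b,L$. We take $\delta$ so small that each
of the finitely many quantities $C\ell^Ch^\epsilon$ met below is at most
$h^\delta$. The symbol $\int_L\dots dp$ stands for $V^{-1}\sum_p$ over the
dual lattice of $\Lambda$, and $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

\subsection{Free case}

The basic quantity is
\[
\cJ(s,k)=\int\frac{dp}{\sqrt{(s^2+a(p)^2)(s^2+a(p+k)^2)}} .
\]

\begin{proposition}\label{prop-J}
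For all $k$ and $s>0$ we have $|k|^2\cJ(s,k)\le C\min(s^{r-1},s^{-2})$.
\end{proposition}

\begin{proof}
Only $s\le1$ needs an argument. Near $\Sigma$ use as coordinates the value
$a=a(p)$ and the nearest point $p_0\in\Sigma$. Then
\begin{equation}
|p-p_0|\le C|a|,\qquad dp=(1+O(a))\,da\,d\wp(p_0).
\label{coord}
\end{equation}
By (\ref{cond-a}), for $\gamma_1\le\gamma_2$ the set
$\{|a(p)|\le\gamma_1,\ |a(p+k)|\le\gamma_2\}$ has measure at most
$C\gamma_1(\gamma_2/|k|)^r$. Hence the zone
$\{s+|a(p)|\asymp\gamma_1,\ s+|a(p+k)|\asymp\gamma_2\}$ contributes at most
$C\gamma_2^{r-1}$ to $|k|^2\cJ$. The sum over dyadic
$s\le\gamma_1\le\gamma_2$ is $O(s^{r-1})$. For the zones with
$\gamma_1>\gamma_2$ interchange $p$ and $p+k$.
\end{proof}

\begin{corollary}\label{cor-chi}
The number $\kappa$ is finite and $\chi$ is H\"older continuous. The
functions $\lambda_m$ have H\"older norms $O((1+m^2)^{-1})$.
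\end{corollary}

\begin{proof}
Since $|g(p+k,p)|\le C|k|$, the zone $\{|s|\le\zeta\}$ contributes
$O(\zeta^r)$ to (\ref{cond-kappa}) and (\ref{chi}). For $\zeta\le1$ the
contribution of the complement has $C^1$ norm $O(\zeta^{-2})$ in $k$.
\end{proof}

Let $\cH=L^2([0,\beta]\times\Lambda;\mathbb C^2)$, with the antiperiodic
Fourier basis $(\beta V)^{-1/2}e^{ip\cdot x-ih\omega_n\tau}$. We introduce the
scaling function
\begin{equation}
\gamma=\gamma_n(p)=\bigl(h^2\omega_n^2+a(p)^2+\bar\gamma^2\bigr)^{1/2},
\qquad \bar\gamma=h\ell^4,
\label{gamma}
\end{equation}
and regard it as a Fourier multiplier on $\cH$. It changes by a factor
$1+O(\ell^{-4})$ when $(h\omega_n,p)$ moves within a cell of its lattice. So
sums can be compared with integrals, and (\ref{coord}) gives
\begin{equation}
\int_L\gamma_n^{-1}dp\le C\ell,\qquad
\int_L\gamma_n^{-2}dp\le\frac{C}{h|\omega_n|},\qquad
T\sum_n\int_L\gamma_n^{-2}dp\le C\ell .
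\label{count}
\end{equation}
Let $\Pi$ be the projector onto the frequencies $h|\omega_n|\le h^{1/2}$.

A \emph{trajectory} is a smooth $\beta$-periodic function
$\tau\mapsto Y(\tau)\in(\bR^N)^\Lambda$. We denote its $L^2$ norm by $\|Y\|$
and its coefficients in the orthonormal Fourier basis by $\hat Y(k,m)$. We
put
\[
\|Y\|_*^2=\|Y\|^2+h^{-2}\|\dot Y\|^2=\sum_{k,m}(1+\nu_m^2)|\hat Y(k,m)|^2 .
\]
A trajectory defines two self-adjoint operators on $\cH$,
\[
\varphi(Y)=\sigma_2\,\phi(Y(\tau)),\qquad
B(Y)=\gamma^{-1/2}\varphi(Y)\gamma^{-1/2}.
\]

\begin{proposition}\label{prop-B}
For every trajectory $Y$
\begin{gather}
\|B(Y)\|_2^2\le(\kappa+o(1))\|Y\|^2,\qquad
\|\Pi B(Y)\|_2^2\le Ch^{r/2}\|Y\|^2,\label{HS}\\
\|B(Y)\|^2\le Ch^r\|Y\|_*^2 .\label{weak}
\end{gather}
\end{proposition}

\begin{proof}
We have
\begin{equation}
\|B(Y)\|_2^2=2\sum_{k,m}T\sum_n\int_L
\frac{|g(p+k,p)\hat Y(k,m)|^2}{\gamma_n(p)\gamma_{n+m}(p+k)}\,dp .
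\label{HSformula}
\end{equation}
Both $\gamma_n(p)^{-1}$ and $\gamma_n(p+k)^{-1}$ decrease with $|\omega_n|$.
By the rearrangement inequality, the sum over $n$ can only grow if we replace
$\gamma_{n+m}$ by $\gamma_n$. This remains true when one factor is cut off by
$\Pi$. Now replace the sums by integrals; $g$ changes by $O(|k|/L)$ within a
cell. Then (\ref{cond-kappa}) gives the first estimate in (\ref{HS}), and
Proposition~\ref{prop-J}, integrated over $s\le2h^{1/2}$, gives the second.

Next, $\gamma\ge\gamma_\circ:=(a^2+\bar\gamma^2)^{1/2}$, and $\gamma_\circ$
acts at fixed $\tau$. By Proposition~\ref{prop-J} again,
\[
\|B(Y)\|^2\le\sup_\tau
\|\gamma_\circ^{-1/2}\phi(Y(\tau))\gamma_\circ^{-1/2}\|_2^2
\le C\bar\gamma^{\,r-1}\sup_\tau\sum_y|Y_y(\tau)|^2 .
\]
The last supremum is at most
$T\sum_m(1+\nu_m^2)^{-1}\|Y\|_*^2\le Ch\|Y\|_*^2$.
\end{proof}

\subsection{Case of a given trajectory}

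The matrix $A+\phi$ is real symmetric and $\phi$ is traceless. So, up to a
constant, the electron part of (\ref{ham}) is the second quantization of
$(A+\phi)\sigma_3-\eta\sigma_1$ in terms of $\Psi$. Let $Z(X)$ be the trace of
its time-ordered exponential along a trajectory $X$. Consider
\begin{equation}
\partial_\tau+(A+\phi(X))\sigma_3-\eta\sigma_1
=-\sigma_1\bigl(\eta+iK+i\varphi(X)\bigr),\qquad
K=i\sigma_1\partial_\tau+\sigma_2A .
\label{herm}
\end{equation}
We use the standard formulae for quadratic Hamiltonians \cite{BSS}. Up to a
positive constant $Z(X)=\det(1+U)$, where $U$ is the monodromy matrix of
(\ref{herm}). If $Z(X)\ne0$, the normalized time-ordered two-point function
is the kernel of the inverse of (\ref{herm}) on antiperiodic functions, and
Wick's rule holds.

The operator $K$ is self-adjoint, with symbol
$h\omega_n\sigma_1+a(p)\sigma_2$. Hence
\begin{equation}
R_X=\bigl(\eta+iK+i\varphi(X)\bigr)^{-1}\quad\text{exists},\qquad
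\|R_X\|\le\eta^{-1},\qquad R_X+R_X^*\ge0 .
\label{R}
\end{equation}
So the real function $Z(X)$ never vanishes, and it is positive because
$Z(0)>0$. Put
\[
S(X)=\log Z(X),\qquad J=\gamma^{-1}(\eta+iK),\qquad
\tR_X=\gamma^{1/2}R_X\gamma^{1/2}=(J+iB(X))^{-1}.
\]
Wick's rule gives
\begin{equation}
S''(X)[Y,Y]=\Tr\bigl(R_X\varphi(Y)\bigr)^2=\Tr\bigl(\tR_XB(Y)\bigr)^2 .
\label{hess}
\end{equation}
Therefore $S(X+sY)$ and $\log\det_2(1+is\tR_XB(Y))$ have the same second
derivative in $s$. The latter function and its first derivative vanish at
$s=0$. Carleman's inequality $|\det_2(1+E)|\le\exp(\frac12\|E\|_2^2)$ now
yields, for \emph{all} $X$ and $Y$,
\begin{equation}
S(X+Y)\le S(X)+S'(X)Y+\tfrac12\|\tR_XB(Y)\|_2^2 .
\label{carleman}
\end{equation}

We shall also need the rough bound
\begin{equation}
\|\tR_X\|\le h^{-C}\bigl(1+\|\phi(X)\|_{L^4}^2\bigr),\qquad
\|\phi\|_{L^4}^4=\int_0^\beta\sum_{x,x'}|\phi_{xx'}|^4\,d\tau .
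\label{rough}
\end{equation}
To see it, write $R_X=R_0-iR_0\varphi R_0-R_0\varphi R_X\varphi R_0$. Here
$\phi$ is a finite sum of multiplication operators $f$ times shifts, and
$\|f\gamma^{-1/2}\|^2\le\|\gamma^{-1/2}f^2\gamma^{-1/2}\|_2
\lessapprox\|f\|_{L^4}^2$ by (\ref{count}).

Much more is true on the set of \emph{regular} trajectories
\begin{equation}
\cU=\bigl\{X:\ \|B(X)\|\le\tfrac12,\ \ \|B(X)(1-\Pi)\|\le h^{1/5}\bigr\}.
\label{U}
\end{equation}

\begin{proposition}\label{prop-regular}
Let $X\in\cU$ and $\kappa'=(1+\kappa)/2$. Then

\smallskip\noindent
{\rm(i)} $\|\tR_X\|\lessapprox1$, and for every trajectory $Y$
\begin{equation}
S(X+Y)\le S(X)+S'(X)Y+\tfrac12\kappa'\|Y\|^2 ;
\label{semiconcave}
\end{equation}

\noindent
{\rm(ii)} $\|S''(X)-S''(0)\|\lessapprox h^\epsilon$ in the operator norm of
$L^2$;

\smallskip\noindent
{\rm(iii)} $S''(0)$ is the Fourier multiplier by Hermitian matrices
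$\chi^h(k,m)$ of norm at most $\kappa'$, and
$\chi^h(k,m)-\chi(k)\lessapprox h^\epsilon$ for $|m|\le h^{-1/4}$.
\end{proposition}

\begin{proof}
Let $R'$ be $R_X$ with $\eta$ replaced by $\bar\gamma$. The operator
$\gamma^{-1}(\bar\gamma+iK)$ is unitary. So successive approximations
converge for $R'$ and give $\|\gamma^{1/2}R'\gamma^{1/2}\|\le2$. From
\[
R_X=R'+(\bar\gamma-\eta)R'^2+(\bar\gamma-\eta)^2R'R_XR'
\]
and (\ref{R}) we get $\|\tR_X\|\le6+4\bar\gamma/\eta\lessapprox1$. Further,
\[
\tR_XB(Y)-J^{-1}(1-\Pi)B(Y)
=\tR_X\Pi B(Y)-i\tR_XB(X)(1-\Pi)J^{-1}B(Y),
\]
and $\|J^{-1}(1-\Pi)\|\le1+\bar\gamma h^{-1/2}$. By (\ref{HS}) and (\ref{U})
\begin{equation}
\|\tR_XB(Y)-J^{-1}(1-\Pi)B(Y)\|_2\lessapprox h^\epsilon\|Y\| .
\label{key}
\end{equation}
Hence $\|\tR_XB(Y)\|_2^2\le\kappa'\|Y\|^2$, and (\ref{carleman}) gives (i).
The second operator in (\ref{key}) does not depend on $X$, so (\ref{hess})
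gives (ii).

By translation invariance $S''(0)$ is a multiplier, and its norm is at most
$\kappa'$ by (\ref{hess}). By (\ref{key}), up to an error
$\lessapprox h^\epsilon$ it equals
\[
2T\sum_n\int_L
\frac{(\eta^2+ss'-aa')\,g^*g\,dp}{(\eta^2+s^2+a^2)(\eta^2+s'^2+a'^2)},
\qquad s=h\omega_n,\quad s'=h\omega_{n+m},
\]
where the sum is restricted to $|s|,|s'|>h^{1/2}$. If $|m|\le h^{-1/4}$, then
$\eta$, $s'-s$ and the sizes of the cells are all $O(h^{1/4}|s|)$. So we may
put $\eta=0$, $s'=s$ and pass to integrals, with an error at most
$Ch^{1/4}|k|^2\int\cJ\,ds\le Ch^{1/4}$. The missing part of the integral
(\ref{chi}) lies in $\{|s|\le2h^{1/2}\}$ and is $O(h^{r/2})$.
\end{proof}

\subsection{Case of a random trajectory}

From now on we keep only the modes $|m|\le m_0$ of the trajectories, where
$m_0\ge h^{-1}$. On this finite-dimensional space consider the probability
measure
\begin{equation}
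d\mu=\mathrm{const}\cdot\exp\bigl(S(X)-\tfrac12\|X\|_*^2\bigr)\,dX .
\label{mu}
\end{equation}
Let $\E$ be its expectation and $\bar R=\E R_X$. The measure is invariant
under translations in $x$ and $\tau$. So $\bar R$ is the multiplier by
$2\times2$ matrices $\bar R_n(p)$. The Feynman--Kac formula gives, at fixed
$h$ and $L$,
\begin{equation}
G_n(p)=-\lim_{m_0\to\infty}\bar R_n(p)\,\sigma_1 .
\label{FK}
\end{equation}
Indeed, the Fourier series of the periodic oscillator process converges in
$L^2$ almost surely. Both $Z(X)$ and the unnormalized two-point function are
continuous on $L^2$ and grow at most exponentially in $\|X\|$, so dominated
convergence applies. All estimates below are uniform in $m_0$.

We recall three known inequalities. Let $\mu_1$ be the Gaussian measure with
density proportional to $\exp(-\frac c2\|X\|_*^2)$. Let $\mu_2$ be a
probability measure with a log-concave density with respect to $\mu_1$. Then
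\begin{gather}
\E_2F(X-\E_2X)\le\E_1F(X)\qquad\text{for convex }F,\label{harge}\\
\Var_2F\le c^{-1}\,\E_2\sup_{\|Y\|_*\le1}|F'(X)Y|^2
\qquad\text{for real }F\in C^1 .\label{BL}
\end{gather}
These are due to Harg\'e \cite{Hr} and to Brascamp and Lieb \cite{BL}. The
third is the non-commutative Khintchine inequality \cite{Bu}: a centred
Gaussian Hermitian matrix $B$ satisfies
\begin{equation}
\E_1\Tr B^{2j}\le(2j)^j\Tr(\E_1B^2)^j,\qquad j=1,2,\dots
\label{NCK}
\end{equation}
It extends to Hilbert--Schmidt operators by finite-rank compression.

\begin{proposition}\label{prop-measure}
With $c=1-\kappa'$ there is a measure $\mu_2$ as above such that
\begin{gather}
\mu\le2\mu_2,\qquad \phi(\E_2X)=0,\label{domination}\\
\E_2\|\tR_X\|^4\lessapprox1,\qquad
\E_2\|S''(X)-S''(0)\|^2\lessapprox h^\epsilon .\label{moments}
\end{gather}
\end{proposition}

\begin{proof}
Define
\[
S^\sharp(X')=\inf_{X\in\cU}
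\Bigl(S(X)+S'(X)(X'-X)+\tfrac12\kappa'\|X'-X\|^2\Bigr).
\]
By (\ref{semiconcave}), $S^\sharp\ge S$ everywhere and $S^\sharp=S$ on $\cU$.
The function $S^\sharp(X')-\frac12\kappa'\|X'\|^2$ is an infimum of affine
functions, hence concave. Let $\mu_2$ be (\ref{mu}) with $S^\sharp$ in place
of $S$. It has a log-concave density with respect to $\mu_1$. It is
translation invariant, so $\E_2X$ is a uniform displacement and
$\phi(\E_2X)=0$. Thus (\ref{harge}) applies to convex functions of $\phi(X)$
without centring.

Let us show that
\begin{equation}
\mu_2(X\notin\cU)\le e^{-\ell^2}.
\label{tail}
\end{equation}
For $B=B(X)$ the operator $\E_1B^2$ is the multiplier by
\begin{equation}
\frac{T}{c\,\gamma_n(p)}\sum_{|m|\le m_0}\int_L
\frac{|g(p,q)|^2\,dq}{(1+\nu_m^2)\gamma_{n+m}(q)}
\le\frac{Ch\ell}{\gamma_n(p)} .
\label{variance}
\end{equation}
So $\|\E_1B^2\|\le C\ell^{-3}$, and $\Tr(\E_1B^2)^2\le Ch\ell^3V\le V$ by
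(\ref{count}).

For $B'=B-\Pi B\Pi$ the operator $\E_1B'^2$ is given by the same sum,
restricted to $h\max(|\omega_n|,|\omega_{n+m}|)>h^{1/2}$. Then either
$\gamma_n(p)\ge\frac12h^{1/2}$, or the sum involves only
$|\nu_m|\ge\frac12h^{-1/2}$. In both cases it is at most $C\ell h^{1/2}$. Note
that $B(1-\Pi)=B'(1-\Pi)$.

Apply Markov's inequality, (\ref{harge}) and (\ref{NCK}) to the convex
functions $\Tr B^{2j}$ and $\Tr B'^{2j}$, with $j=\lceil\ell^2\rceil$. We get
\[
\mu_2(X\notin\cU)\le
V(8j)^j(C\ell^{-3})^{j-2}+V(2jh^{-2/5})^j(C\ell h^{1/2})^{j-2},
\]
which implies (\ref{tail}) since $V\le e^{d\ell}$.

The unnormalized densities of $\mu$ and $\mu_2$ agree on $\cU$, the first
never exceeds the second, and $\mu_2(\cU)\ge\frac12$. Hence $\mu\le2\mu_2$.

The contribution of $\cU$ to (\ref{moments}) is estimated by
Proposition~\ref{prop-regular}. Outside $\cU$ we use (\ref{rough}) and
$\|S''(X)\|\le C\|\tR_X\|^2$. By (\ref{harge}) each fixed moment of
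$\|\phi(X)\|_{L^4}$ is at most $(V/h)^C\le e^{C\ell}$. So by (\ref{tail}) and
the Cauchy--Schwarz inequality this contribution is at most
$e^{C\ell-\ell^2/2}$.
\end{proof}

In particular $\Var F\le\E|F-\E_2F|^2\le2\Var_2F$. So (\ref{BL}) controls the
variances with respect to $\mu$, although we do not know that $\mu$ is
log-concave.

\section{Calculations}\label{sect-2}

\subsection{Dyson equation}

\begin{proposition}\label{prop-dyson}
The matrices $\bar R_n(p)$ are invertible,
$\bar R_n(p)\lessapprox\gamma_n(p)^{-1}$, and uniformly in $n$ and $p$
\begin{equation}
\bar R_n(p)^{-1}-\Bigl(\eta+ih\omega_n\sigma_1+ia(p)\sigma_2
+T\sum_m\int_L\lambda_{n-m}(p,q)\,\sigma_2\bar R_m(q)\sigma_2\,dq\Bigr)
\lessapprox h^{1+\epsilon}.
\label{dyson}
\end{equation}
\end{proposition}

\begin{proof}
The bound on $\bar R$ follows from Proposition~\ref{prop-measure}. We write
$R=R_X$ and $\varphi=\varphi(X)$.

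\smallskip\noindent
\emph{Integration by parts.}
Let $\cC$ be the multiplier by $(1+\nu_m^2-\chi^h(k,m))^{-1}$, which is
$O((1+m^2)^{-1})$. Let $X'$ be an independent centred Gaussian trajectory with
covariance $\cC$. Put
\[
\cW[M]=\E'\,\varphi(X')M\varphi(X'),\qquad
Y=\cC\bigl(\nabla S(X)-S''(0)X\bigr).
\]
Integration by parts in (\ref{mu}) gives $\E XF=\E\,\cC\nabla F+\E YF$. Hence
\[
\E\,\varphi R=-i\E\,\cW[R]R+\E\,\varphi(Y)R .
\]
We insert this in $R_0^{-1}\bar R=1-i\E\,\varphi R$. The operators
$\cW[R-\bar R]$ and $\varphi(Y)$ have mean zero, the second by translation
invariance. So next to them we may replace $R$ by $R-R_0=-iR\varphi R_0$. This
gives
\begin{equation}
\bigl(R_0^{-1}+\cW[\bar R]\bigr)\bar R=1+\cE R_0,\qquad
\cE=\E\,\bigl(i\cW[R-\bar R]-\varphi(Y)\bigr)R\varphi .
\label{SD}
\end{equation}
The operator $\cE$ is a multiplier, and we claim that
$\cE\lessapprox h^{1+\epsilon}$.

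Fix $(p,n)$, let $e,e'\in\cH$ be unit vectors in the corresponding
two-dimensional subspace, and put $v=R\varphi e'$. As in (\ref{variance}),
$\E_1\|\gamma^{-1/2}\varphi e'\|^2\lessapprox h$. The fourth moment of a
Gaussian vector is at most three times the square of the second. So
(\ref{harge}), (\ref{domination}) and (\ref{moments}) give
\begin{equation}
\E\|\gamma^{1/2}v\|^2\lessapprox h .
\label{v}
\end{equation}

\smallskip\noindent
\emph{The term with $Y$.}
For $k\ne0$ the coefficient $\hat Y(k,m)$ has mean zero. Its derivative in
$X$ has norm at most $C(1+m^2)^{-1}\|S''(X)-S''(0)\|$. By (\ref{BL}) and
(\ref{moments}), $\E|\hat Y(k,m)|^2\lessapprox h^\epsilon(1+m^2)^{-2}$. The
modes with $k=0$ do not enter $\varphi(Y)$. Therefore
\[
\E\|\gamma^{-1/2}\varphi(Y)e\|^2\le\frac{CT}{V}\sum_{k\ne0,\,m}
\frac{\E|\hat Y(k,m)|^2}{\gamma_{n+m}(p+k)}\lessapprox h^{1+\epsilon}.
\]
With (\ref{v}) this gives
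$\E\langle e,\varphi(Y)v\rangle\lessapprox h^{1+\epsilon}$.

\smallskip\noindent
\emph{The term with $\cW$.}
Here we have to estimate $\E\langle u,v\rangle$, where
$u=\cW[R^*-\bar R^*]e$. Expanding the covariance of $\phi(X')$ in a Fourier
series, we find for every operator $M$
\begin{equation}
(\cW[M]e)(\tau,x)=TV^{-1/2}\sum_{x':\,|x'-x|\le C}\ \sum_m
e^{-ih\nu_m\tau}\sigma_2\,(Mf_{x,x',m})(\tau,x').
\label{Wformula}
\end{equation}
The vectors $f_{x,x',m}$ are deterministic and have the form
\[
\beta^{-1/2}e^{-ih\omega_{n-m}\tau}\int_L\hat f(q)e^{iq\cdot y}\,dq,
\qquad |\hat f(q)|\le C(1+m^2)^{-1}.
\]
By (\ref{count}), $\|\gamma^{-1/2}f_{x,x',m}\|\lessapprox(1+m^2)^{-1}$. For
the same reason $\|1_{x'}\gamma^{-1/2}\|\lessapprox1$, where $1_{x'}$ is the
restriction to one site. Thus (\ref{Wformula}) and (\ref{moments}) give
$\E\|u\|^2\lessapprox h^2$.

Each single frequency of $u$ is smaller. The derivative of $\tR_X$ in a
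direction $Y'$ is $-i\tR_XB(Y')\tR_X$. So (\ref{weak}), (\ref{BL}) and
(\ref{moments}) show that for deterministic $f_1,f_2$
\[
\Var\langle f_1,R^*f_2\rangle\lessapprox
h^r\|\gamma^{-1/2}f_1\|^2\|\gamma^{-1/2}f_2\|^2 .
\]
We apply this to the terms of (\ref{Wformula}), with $f_1$ supported on one
site and one frequency, and sum over $x$. For every $n'$ the component
$u_{n'}$ of $u$ at the frequency $\omega_{n'}$ then satisfies
$\E\|u_{n'}\|^2\lessapprox h^{2+r}$.

Now split the frequencies at $|n'|=h^{-r/2}$. The low part of $u$ has mean
square $\lessapprox h^{2+r/2}$, and $\E\|v\|^2\lessapprox1$ by (\ref{v}). The
high part of $v$ has mean square $\lessapprox h^{r/2}$, again by (\ref{v}).
Hence $\E\langle u,v\rangle\lessapprox h^{1+r/4}$, and the claim is proved.

\smallskip\noindent
\emph{Conclusion.}
Since $\|R_0\|\le C/h$, the right-hand side of (\ref{SD}) is invertible. The
multiplier $\cW[\bar R]$ is the sum in (\ref{dyson}) with $\lambda_m$ replaced
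by
\[
\lambda^h_m=g\,(1+\nu_m^2-\chi^h)^{-1}g^*\,1_{\{|m|\le m_0\}} .
\]
By (\ref{count}) it is $\lessapprox h$. So (\ref{SD}) gives
$\bar R^{-1}-R_0^{-1}-\cW[\bar R]\lessapprox h^{1+\epsilon}$. Finally,
$\sum_m\sup|\lambda_m^h-\lambda_m|\lessapprox h^\epsilon$ by
Proposition~\ref{prop-regular}(iii).
\end{proof}

Let us record the symmetries of $\bar R$. The law of $\phi(X)$ is invariant
under $(\tau,x)\mapsto(-\tau,-x)$. For $x$ this follows from (\ref{cond-a})
and (\ref{cond-phi}); for $\tau$ it follows by transposing the real symmetric
factors in $Z(X)$. Hence $\bar R$ commutes with the antilinear map
$f(\tau,x)\mapsto\sigma_2\overline{f(-\tau,-x)}$, which preserves $(p,n)$. So
$\bar R_n(p)$ is a real linear combination of $1$ and the $i\sigma_j$. The
identity $\sigma_3R_X\sigma_3=R_X^*$ excludes $i\sigma_3$. With (\ref{R}) we
obtain
\begin{equation}
\bar R_n(p)=r_0-ir_1\sigma_1-ir_2\sigma_2,\qquad
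r_j=r_j(n,p)\in\bR,\quad r_0\ge0 .
\label{form}
\end{equation}

\subsection{Eliashberg equations}

Write (\ref{eli}) as $z=b+i\omega+\cK(z/|z|)$. The operator $\cK$ has a
non-negative kernel, and $\cK1\le C$. It suffices to solve the equation on
$\bZ\times\Sigma$, since it then defines $z_n(p)$ for all $p$. For $\Re z>0$
put
\[
\mathsf u(z)=\operatorname{arsinh}\frac{\Im z}{\Re z},\qquad
\mathsf e(u)=\frac1{\cosh u}+i\tanh u,\qquad\text{so that}\quad
\mathsf e(\mathsf u(z))=\frac z{|z|} .
\]
Differentiation gives
\begin{equation}
|d\mathsf e|=\Re\mathsf e\,|du|,\qquad
|d\mathsf u|\le\frac{|dz|}{\Re z},\qquad
|d\mathsf u|\le\frac{|d\Re z|}{\Re z}+\frac{|d\Im z|}{|z|} .
\label{diff}
\end{equation}
The equation becomes $u=\cF(u)$, where
$\cF(u)=\mathsf u(b+i\omega+\cK\mathsf e(u))$.

\begin{proposition}\label{prop-contraction}
For $0<b\le1$ equation $(\ref{eli})$ has exactly one solution $z=z^b$ with
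$\Re z>0$. Every real continuous function $u$ on $\bZ\times\Sigma$ satisfies
\begin{equation}
\sup|u-\mathsf u(z^b)|\le Cb^{-1}\sup|u-\cF(u)| .
\label{stability}
\end{equation}
Moreover $z^b_{-n-1}=\overline{z^b_n}$, and for $n\ge0$
\begin{equation}
\Im z^b_n\ge\omega_n,\qquad 0\le\Re z^b_n-b\le C/\omega_n .
\label{zbounds}
\end{equation}
\end{proposition}

\begin{proof}
By the first two relations in (\ref{diff})
\[
|d\cF(u)|\le\frac{\cK\Re\mathsf e(u)}{b+\cK\Re\mathsf e(u)}\,\sup|du|
\le\frac C{b+C}\,\sup|du| .
\]
Every $\cF(u)$ is at a finite uniform distance from $\mathsf u(b+i\omega)$. So
the contraction principle gives existence, uniqueness and (\ref{stability}).

Start the iterations from $u=0$. They preserve the class of functions with
$u_{-n-1}=-u_n$ and $u_n\ge0$ for $n\ge0$. Indeed, in this class write
$\mathsf e(u_n)=\sin\vartheta_n+i\cos\vartheta_n$ with
$0\le\vartheta_n\le\pi/2$ for $n\ge0$. Then
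\begin{equation}
b+i\omega+\cK\mathsf e(u)
=(b+\cK^+\sin\vartheta)+i(\omega+\cK^-\cos\vartheta),
\label{angles}
\end{equation}
where $\cK^\pm$ act on $\{n\ge0\}\times\Sigma$ and have the non-negative
kernels $\pi t(\lambda_{n-m}\pm\lambda_{n+m+1})$. This proves the symmetry and
the first bound. It follows that $\sin\vartheta_n\le C/\omega_n$ for the
solution, and (\ref{angles}) gives the second bound.
\end{proof}

\subsection{Green function}

It remains to carry out the integration across the Fermi surface in
(\ref{dyson}). Using (\ref{form}), define for all $p\in\bT^d$
\begin{align}
z'_n(p)&=b+i\omega_n+t\sum_m\int_L\lambda_{n-m}(p,q)\,(r_0+ir_1)(m,q)\,dq,
\label{zprime}\\
\varsigma'_n(p)&=-t\sum_m\int_L\lambda_{n-m}(p,q)\,r_2(m,q)\,dq .
\label{sprime}
\end{align}
Then $\Re z'\ge b$. By Corollary~\ref{cor-chi} and (\ref{count}), the
functions $z'_n-i\omega_n$ and $\varsigma'_n$ have H\"older norms
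$\lessapprox1$. The inverse of the bracket in (\ref{dyson}) is
\begin{equation}
M=\frac{h\Re z'-ih\Im z'\,\sigma_1-i(a+h\varsigma')\sigma_2}
{h^2|z'|^2+(a+h\varsigma')^2},\qquad M\lessapprox\gamma^{-1}.
\label{M}
\end{equation}
A change of $M^{-1}$ of size $\lessapprox h^{1+\epsilon}$ changes $M$ by
$\lessapprox h^{1+\epsilon}\gamma^{-2}$. By (\ref{count}) the integral of this
over $q$ is $\lessapprox h^\epsilon$. So, by Proposition~\ref{prop-dyson}, we
may replace $\bar R$ by $M$ in (\ref{zprime}) and (\ref{sprime}) with an error
$\lessapprox h^\epsilon$.

Let $F$ have H\"older norm at most $1$, with the exponent of
Corollary~\ref{cor-chi}, and let $|m|\le h^{-1/2}$. We claim that
\begin{equation}
\int_LFM_m\,dq-\pi\int_\Sigma F\,\frac{\Re z'_m-i\Im z'_m\,\sigma_1}{|z'_m|}
\,d\wp+i\sigma_2\operatorname{p.v.}\!\int\frac{F\,dq}{a}
\lessapprox h^\epsilon .
\label{across}
\end{equation}
Within a lattice cell $F$ changes by $O(h^\epsilon)$ and $M^{-1}$ by
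$\lessapprox h^{1+\epsilon}$. So we may replace $\int_L$ by $\int$.

In the zone $\{|a|>h^{1/4}\}$ we have
$M_m+i\sigma_2/a\lessapprox h^{1/2}a^{-2}$. Since $F$ is H\"older continuous,
this zone gives the principal value up to an error $\lessapprox h^\epsilon$.

In the zone $\{|a|\le h^{1/4}\}$ we use the coordinates (\ref{coord}) and
freeze $F$, $z'$, $\varsigma'$ and the Jacobian at the nearest point of
$\Sigma$. The errors are of the same two kinds as in a cell. The integrals
over $|a|\le h^{1/4}$ are now elementary:
\[
\int\frac{h|z'|\,da}{h^2|z'|^2+(a+h\varsigma')^2}-\pi\lessapprox h^{1/4},
\qquad
\int\frac{(a+h\varsigma')\,da}{h^2|z'|^2+(a+h\varsigma')^2}
\lessapprox h^{3/4}.
\]
This proves (\ref{across}).

If $|m|>h^{-1/2}$, all terms of (\ref{across}) are $\lessapprox1$. Their
scalar parts are $\lessapprox|\omega_m|^{-1}\le Ch^{1/2}$, by (\ref{M}) and
(\ref{count}). For $|n|\le h^{-1/4}$ these $m$ have total weight $O(h^{1/2})$
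in (\ref{zprime}) and (\ref{sprime}). Summing over $m$ we conclude that
\begin{equation}
z'=b+i\omega+\cK(z'/|z'|)+E,\qquad \varsigma'=\varsigma+E',
\label{approx}
\end{equation}
where $E_n,E'_n\lessapprox h^\epsilon$ for $|n|\le h^{-1/4}$, while for the
other $n$ we have $E_n,E'_n\lessapprox1$ and
$\Re E_n\lessapprox h^\epsilon$.

On the segment between $z'_n$ and $z'_n-E_n$ the real part is at least $b$. If
$|n|>h^{-1/4}$, the modulus there is at least $|\omega_n|/2$. By the last
relation in (\ref{diff}), the function $u=\mathsf u(z')$ satisfies
$u-\cF(u)\lessapprox h^\epsilon$ for all $n$. Now (\ref{stability}) gives
$z'/|z'|-z^b/|z^b|\lessapprox h^\epsilon$ on $\bZ\times\Sigma$. By
(\ref{approx}), $z'-z^b-E\lessapprox h^\epsilon$ on $\bZ\times\bT^d$.
Combining this with (\ref{dyson}), (\ref{form}) and (\ref{FK}), we have
proved our first main result.

\begin{theorem}\label{thm-green}
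Assume $(\ref{cond-a})$--$(\ref{cond-kappa})$ and fix $t>0$. There is
$\delta>0$ such that the following holds for small $h$, for
$h^\delta\le b\le1$ and for $h^{-3}\le L\le\exp(h^{-\delta})$. The Green
function has the form
\begin{equation}
G_n(p)^{-1}=\tilde a_n(p)\,\sigma_3-ih\,\tilde\omega_n(p)
-h\,\Phi_n(p)\,\sigma_1
\label{result}
\end{equation}
with real coefficients. Uniformly in $p$, $b$, $L$ and $|n|\le h^{-1/4}$,
\begin{equation}
\Phi_n=\Re z^b_n+O(h^\delta),\qquad
\tilde\omega_n=\Im z^b_n+O(h^\delta),\qquad
\tilde a_n=a+h\varsigma+O(h^{1+\delta}),
\label{result2}
\end{equation}
where $z^b$ is the unique solution of the Eliashberg equations $(\ref{eli})$
with positive real part and $\varsigma$ is given by $(\ref{shift})$. For
$|n|>h^{-1/4}$ the same holds with the last two remainders multiplied by
$|n|$.
\end{theorem}

\subsection{Vanishing field}

Let us first pass to the limit $b\to0$ in (\ref{eli}). The Eliashberg
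criterion for superconductivity is expressed through the number
\begin{equation}
\rho(t)=\sup_{f\ne0}\frac{(f,\cK^+f)}{(f,Df)},\qquad D=\omega+\cK^-1,
\label{rho}
\end{equation}
where $(f,f')=\sum_{n\ge0}\int_\Sigma f_nf'_n\,d\wp$. It is the top eigenvalue
of the gap equation linearized at the normal state.

\begin{proposition}\label{prop-limit}
{\rm(i)} As $b\to+0$, each $z^b_n$ converges uniformly to $z^0_n$, where
$z^0$ solves $(\ref{eli})$ with $b=0$. The quantity
\begin{equation}
\cM(t)=\pi t\sum_{n\in\bZ}\int_\Sigma\frac{\Re z^0_n}{|z^0_n|}\,d\wp
\label{orderparameter}
\end{equation}
is finite. It is positive if $\rho(t)>1$ and zero if $\rho(t)\le1$.

\smallskip\noindent
{\rm(ii)} We have $\rho(t)\le1$ for large $t$. If $g$ does not vanish
identically on $\Sigma\times\Sigma$, then $\rho(t)\to\infty$ as $t\to0$.
\end{proposition}

\begin{proof}
(i) By (\ref{angles}) the angles $\vartheta^b$ of the solution are obtained
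by iterating the map
\[
\vartheta\mapsto
\arctan\frac{b+\cK^+\sin\vartheta}{\omega+\cK^-\cos\vartheta},
\]
starting from $\vartheta=\pi/2$. This map is increasing in $\vartheta$ and in
$b$. So $\vartheta^b$ decreases to a limit $\vartheta^0$ as $b\to0$, and
dominated convergence in (\ref{angles}) gives the convergence of $z^b_n$. By
(\ref{zbounds}), $\vartheta^0_n\le C\omega_n^{-2}$. Hence $\cM(t)$ is finite,
and it vanishes exactly when $\vartheta^0=0$.

Let $\rho>1$. The operator $D^{-1/2}\cK^+D^{-1/2}$ is compact, symmetric and
positivity preserving. So $\cK^+f=\rho Df$ for some $f\ge0$, $f\ne0$, and this
equation shows that $f$ is bounded. For small $s>0$ we have
$\tan(sf)\le D^{-1}\cK^+\sin(sf)$. Therefore all the iterates stay above $sf$,
for every $b$, and $\vartheta^0\ge sf$.

Conversely, let $\vartheta=\vartheta^0\ne0$, and put $f=\sin(\vartheta/2)$,
$w=\cos(\vartheta/2)$. Multiply the equation
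$\sin\vartheta\,(\omega+\cK^-\cos\vartheta)=\cos\vartheta\,\cK^+\sin\vartheta$
by $f/(2w)$ and integrate. With primes marking the second variable, we get\[
(f,Df)-2(f^2,\cK^-f^2)=\iint\cK^+ff'\Bigl(ww'-f^2\frac{w'}w\Bigr).
\]
Symmetrize the integrand. Since $f^2w'/w+f'^2w/w'\ge2ff'$ and $ww'+ff'\le1$,
the right-hand side is at most $(f,\cK^+f)-2(f^2,\cK^+f^2)$. Thus
\[
0<(f,Df)\le(f,\cK^+f)-2\bigl(f^2,(\cK^+-\cK^-)f^2\bigr).
\]
The kernels of $\cK^+$ and $\cK^+-\cK^-$ are positive on the same set
$\{g\ne0\}$. So the subtracted term is strictly positive, and $\rho>1$.

(ii) We have $(f,\cK^-f)\le(f,(\cK^-1)f)$, and $\|\cK^+-\cK^-\|\le C/t$ by
Schur's test. As $\omega_n\ge\pi t$, this gives the first statement.

For the second take $f_n=1/\omega_n$ if $\omega_n\le1$, and $f_n=0$ otherwise.
Since $\cK^-1=\pi t\sum_{|j|\le n}\int\lambda_j\,d\wp\le C\omega_n$, we have
$(f,Df)\le Ct^{-1}|\log t|$. Since $\lambda_j\ge|g|^2/2$ for $|\nu_j|\le1$, we
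have $(f,\cK^+f)\ge C^{-1}t^{-1}|\log t|^2$. Here $C$ does not depend on $t$.
\end{proof}

Now consider the \emph{pair amplitude} $\langle P_x\rangle$. Fourier inversion
of the off-diagonal entries of $G$ gives
\begin{equation}
\langle P_x\rangle=T\sum_n\int_L
\frac{h\Phi_n\,dp}{\tilde a_n^2+h^2\tilde\omega_n^2+h^2\Phi_n^2}.
\label{pair}
\end{equation}
By Theorem~\ref{thm-green} and (\ref{zbounds}), the denominator is at least
$C^{-1}(a^2+h^2\omega_n^2)$. Write $\Phi_n=(\Re z^b_n-b)+O(b)$. The second
part contributes $O(hb|\log h|)$ to (\ref{pair}). For the first part the
$n$-th term is $O(h\omega_n^{-2})$. Divided by $h$, it tends to the $n$-th
term of (\ref{orderparameter}) as $h,b\to0$, by (\ref{coord}). Hence,
uniformly in the range (\ref{range}),
\begin{equation}
\langle P_x\rangle=h\bigl(\cM(t)+o(1)\bigr)\qquad
\text{as } h\to0,\quad b|\log h|\to0 .
\label{pairL}
\end{equation}

For this quantity the restriction on the volume can be removed. Let
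$f_L(\eta)=-TV^{-1}\log\Tr e^{-\beta H}$ be the free energy per site. It is
even and concave in $\eta$, and $f_L'=-2\langle P_x\rangle$.

\begin{proposition}\label{prop-volume}
The limit $f=\lim_{L\to\infty}f_L$ exists, and $|f-f_L|\le C/L$ uniformly in
$h\le1$ and $\eta$.
\end{proposition}

\begin{proof}
Interpolate linearly between the Hamiltonian on the torus of side $jL$ and the
sum of the Hamiltonians on $j^d$ tori of side $L$. Their difference consists
of $O(j^dL^{d-1})$ terms, each bounded by $C(1+|X_y|)$ for some $y$.

In every interpolating Hamiltonian $H'$ the variable $X_y$ enters only through
its oscillator $H_y$ and a term bounded by $C|X_y|$. By Jensen's inequality and
the monotonicity of the trace of the exponential,
\[
\beta\langle|X_y|\rangle\le
\log\frac{\Tr e^{-\beta(H'-|X_y|)}}{\Tr e^{-\beta H'}}\le
\log\frac{\Tr e^{-\beta(H_y-C|X_y|)}}{\Tr e^{-\beta(H_y+C|X_y|)}}\le C\beta .
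\]
The last two traces are over $L^2(\bR^N)$, and the last step uses
$C|X_y|\le\frac14|X_y|^2+C^2$ and $\beta h=1/t$. So $|f_{jL}-f_L|\le C/L$.
Comparing $f_L$ and $f_{L'}$ with $f_{LL'}$ finishes the proof.
\end{proof}

\begin{theorem}\label{thm-pair}
Assume $(\ref{cond-a})$--$(\ref{cond-kappa})$ and fix $t>0$. Let $\eta=bh$,
where $b\ge2h^\delta$ and $b|\log h|\to0$ as $h\to0$. Then
\begin{equation}
\lim_{h\to0}\ \limsup_{L\to\infty}\
\bigl|h^{-1}\langle P_x\rangle-\cM(t)\bigr|=0 .
\label{final}
\end{equation}
The limit $\cM(t)$ is positive if and only if $\rho(t)>1$. In particular it
vanishes for large $t$, and it is positive for all small $t$ unless $g=0$ on
$\Sigma\times\Sigma$.
\end{theorem}

\begin{proof}
By concavity, all limit points of $f_L'(\eta)$ as $L\to\infty$ lie between the
difference quotients of $f$ on $[\eta/2,\eta]$ and on $[\eta,2\eta]$. By
Proposition~\ref{prop-volume}, these differ by $O(h^3/\eta)=o(h)$ from the
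quotients of $f_{L_0}$ with $L_0=\lceil h^{-3}\rceil$. The latter equal
$-2h(\cM(t)+o(1))$ by (\ref{pairL}). The other statements are those of
Proposition~\ref{prop-limit}.
\end{proof}

\begin{remark}\label{rem-final}
(i) Without phonons the same field gives only
$\langle P_x\rangle=O(\eta|\log h|)=o(h)$. So for $\rho(t)>1$ the pairing in
(\ref{final}) is produced by the phonons, and to leading order it does not
depend on the field.

\smallskip\noindent
(ii) If $\rho(t)\le1$, then $z^0_n=i(\omega+\cK^-1)_n$ for $n\ge0$. In this
case Theorem~\ref{thm-green} with $b\to0$ is Migdal's formula for the
self-energy of the normal metal.

\smallskip\noindent
(iii) The field may be as small as $2h^{1+\delta}$, far below the temperature
and the gap, but it tends to zero together with $h$. We do not prove
long-range order at fixed $h$ and $\eta=0$. For $d=2$, which our theorems
include, no such order is expected at positive temperature.
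\end{remark}

\end{document}
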